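\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\p}{\psi}
\newcommand{\la}{\lambda}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[On the viscosity comparison principle]{On the viscosity comparison
principle for degenerate complex Monge-Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eyssidieux, Guedj and Zeriahi stated a global viscosity comparison principle
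for the equation $(\omega+dd^c\f)^n=e^\f v$ on a compact complex manifold.
They later restricted it to the ample locus because of a gap in the proof.
We show that the original statement is false. We give a short proof of the
restricted one, which avoids the Jensen-Ishii maximum principle, and show that
it is optimal on K\"ahler manifolds. Under the original hypotheses, comparison
holds outside a pluripolar set.

We also construct a semipositive and big form on a projective manifold for
which the bounded solution is discontinuous.
\end{abstract}

\maketitle

\section*{Introduction}

Viscosity methods were brought to complex Monge-Amp\`ere equations on compact
manifolds by Eyssidieux, Guedj and Zeriahi \cite{EGZ11}. Let $X$ be a compact
connected complex manifold of dimension $n$, let $\omega$ be a closed real
$(1,1)$-form with ${\mathcal C}^2$ local potentials, and let $v>0$ be a
continuous volume form. Theorem A of \cite{EGZ11} asserts that every bounded
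viscosity subsolution of
$$
(\omega+dd^c\f)^n=e^{\f}v \leqno{(DMA)}
$$
lies below every bounded viscosity supersolution, everywhere on $X$. Its main
application was the continuity of solutions when $\omega\ge0$ and
$\int_X\omega^n>0$.

Streets \cite{Str} found a gap in the proof. The erratum \cite{EGZ17} recovers
the inequality on the ample locus, when $X$ is K\"ahler and $\{\omega\}$ is
big, by doubling the variables and applying the Jensen-Ishii maximum
principle. This is the simplest correct argument we know in the literature. It
leaves open what happens at the other points.

\emph{The original statement cannot be proved at full strength, because it is
false.} Section \ref{sec:example} gives an explicit counterexample on the
blow-up of $\PP^2$ at a point. Our first result keeps the hypotheses of
\cite{EGZ11} and corrects the conclusion.

\vskip.2cm
\noindent{\bf Theorem A.}
{\em Let $X,\omega,v$ be as above and let $u$ be a bounded subsolution of
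$(DMA)$.
\begin{enumerate}[(i)]
\item Every bounded supersolution $w$ satisfies $u\le w$ on the ample locus of
$\{\omega\}$, hence on $X$ if $\{\omega\}$ is a K\"ahler class.
\item Every bounded supersolution $w$ satisfies $u\le w$ outside a locally
pluripolar set, and everywhere if $w$ is continuous.
\item If $Z\subset X$ is an irreducible analytic set of dimension $k\ge1$ with
$\int_Z\omega^k=0$, then some bounded supersolution satisfies $w\le u-1$
on $Z$.
\end{enumerate}}
\vskip.2cm

Here a point is in the ample locus if there is a quasi-plurisubharmonic
function $\p$, bounded near that point, such that $\omega+dd^c\p$ dominates a
hermitian metric on $X$.

\vskip.2cm
\noindent{\bf Corollary B.}
{\em Assume that $X$ is K\"ahler and that $(DMA)$ has a bounded subsolution.
The set of points where all bounded subsolutions lie below all bounded
supersolutions is exactly the ample locus. In particular the global comparison
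principle holds if and only if $\{\omega\}$ is a K\"ahler class.}
\vskip.2cm

The proof of (i) takes about a page. As in \cite{EGZ17}, we perturb $u$ by a
K\"ahler current and work near a maximum point. There we replace $u$ by its
maximum with a quadratic polynomial, which makes the right hand side of the
equation constant. An ordinary convolution is then a test function for $w$.
The supersolution is never regularized. We need no doubling of variables,
Alexandrov theorem, Jensen lemma or Monge-Amp\`ere measure: the only result
quoted is the description of subharmonic functions by test functions.

The supersolutions in (iii) are made by lowering a function along $Z$. One
might therefore hope to save the application to continuity by narrowing the
notion of supersolution. This is impossible.

\vskip.2cm
\noindent{\bf Theorem C.}
{\em There exist a projective manifold $X$, a smooth closed form $\omega\ge0$
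with $\int_X\omega^n>0$ and a smooth volume form $v>0$, such that the bounded
pluripotential solution of $(DMA)$ is not continuous.}
\vskip.2cm

This gives a negative answer to the question left open in \cite{EGZ17}.
Continuity is known when $\omega$ comes from a K\"ahler form on a normal space
of which $X$ is a resolution \cite{CC}, and on surfaces \cite{Qin,DZZ}. The
closest earlier result is due to Qin \cite{Qin}, who found a semipositive big
form $\omega$ and a H\"older continuous $\omega$-psh function which is not a
limit of smooth ones. His example rests on a ruled surface with dense unitary
monodromy, to which a null curve is attached. The same block appears twice in
ours, where the task is to rule out all \emph{continuous} approximations.

\smallskip

Section 1 proves (i) and gives the explicit counterexample. It can be read on
its own. Section 2 completes the proofs of Theorem A and Corollary B with the
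help of Bedford-Taylor theory. Section 3 proves Theorem C, and Section 4 draws
the consequences for the other statements of \cite{EGZ11}.

\section{The comparison principle on the ample locus}

\subsection{Definitions}

A function $q$ \emph{touches $u$ from above} at $x$ if it is ${\mathcal C}^2$
near $x$, $q\ge u$ near $x$ and $q(x)=u(x)$. Touching from below is defined in
the same way. We use the definitions of \cite{EGZ11}.

\begin{defi}
An upper semicontinuous (usc) function $u$ is a subsolution of $(DMA)$ if,
whenever $q$ touches $u$ from above at $x$,
$$\omega+dd^cq\ge0\quad\text{and}\quad(\omega+dd^cq)^n\ge e^qv\quad\text{at }x.$$
A lower semicontinuous (lsc) function $w$ is a supersolution if, whenever $q$
touches $w$ from below at $x$ and $\omega+dd^cq\ge0$ at $x$, we have
$(\omega+dd^cq)^n\le e^qv$ at $x$.
\end{defi}

Write $Hq=(\partial^2q/\partial z_j\partial\bar z_k)$ in a chart. Adding a
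local potential of $\omega$ to the unknown turns $(DMA)$ into
\begin{equation}\label{eq:loc}
\det HU=e^Uf,
\end{equation}
with $f$ continuous. We denote by $U_\de$ the convolution of $U$ with a
standard radial kernel.

Lemmas \ref{lem:conv} and \ref{lem:trunc}, Proposition \ref{prop:local} and
the proof of (i) allow $v\ge0$, as in \cite{EGZ17}. They also allow
subsolutions to take the value $-\infty$ and supersolutions the value
$+\infty$.

\subsection{Subsolutions of $\det HU=c$}

The first lemma is the classical linearization of the determinant, due to
Gaveau and Krylov and also used in \cite[Section 1]{EGZ11}. See \cite{DN} for
smooth approximation of subsolutions to more general equations.

\begin{lem}\label{lem:conv}
Let $c\ge0$ be a constant and $U$ a locally bounded usc function. Assume that
every $q$ touching $U$ from above satisfies $Hq\ge0$ and $\det Hq\ge c$ at the
contact point. Then $U$ is plurisubharmonic (psh) and $\det HU_\de\ge c$.
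\end{lem}

\begin{proof}
Diagonalization and the arithmetic-geometric mean inequality show that a
hermitian matrix $N$ satisfies $N\ge0$ and $\det N\ge c$ if and only if
$\tr(AN)\ge nc^{1/n}$ for all hermitian $A>0$ with $\det A=1$.

Fix such an $A$. The operator $\Delta_A=\tr(AH\,\cdot\,)$ is a Laplacian in
suitable linear coordinates. An usc function is subharmonic if every function
touching it from above has nonnegative Laplacian at the contact point
\cite[Proposition 3.2.10$'$]{Hor}. Hence $U-nc^{1/n}|z|^2/\tr A$ is
$\Delta_A$-subharmonic, and $\Delta_AU_\de\ge nc^{1/n}$. As $A$ is arbitrary,
$HU_\de\ge0$ and $\det HU_\de\ge c$. Finally $U$ is subharmonic, so it is the
decreasing limit of the psh functions $U_\de$.
\end{proof}

\begin{lem}\label{lem:trunc}
Let $U$ be a subsolution of \eqref{eq:loc} on a ball, and let $s,c$ be
constants with $0\le c\le e^sf$ on that ball. Then Lemma \ref{lem:conv}
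applies to
$$\tilde U=\max\big(U,\ s+c^{1/n}|z|^2\big).$$
\end{lem}

\begin{proof}
Let $q$ touch $\tilde U$ from above at $z$. If $\tilde U(z)=U(z)$, then $q$
touches $U$ and $U(z)\ge s$, so $Hq\ge0$ and $\det Hq\ge e^sf\ge c$ at $z$.
Otherwise $q$ touches the polynomial, and $Hq(z)\ge c^{1/n}I$.
\end{proof}

\subsection{Proof of Theorem A (i)}

The next statement plays the role of \cite[Lemma 1.2]{EGZ17}.

\begin{prop}\label{prop:local}
Let $U$ be a subsolution and $W$ a supersolution of \eqref{eq:loc} near $0$.
Let $0<\la<1$, and assume that $\Psi-2b|z|^2$ is psh for some $b>0$. If
$(1-\la)U+\la\Psi-W$ has a finite local maximum at $0$, then
$$U(0)-W(0)\le-n\log(1-\la).$$
\end{prop}

\begin{proof}
Fix $\eta>0$. Near $0$, Lemma \ref{lem:trunc} applies with $s=U(0)-\eta$ and
$c=e^{U(0)-2\eta}f(0)$. We have $\tilde U(0)=U(0)$, and
$\tilde U\le U(0)-\eta/2$ at the points near $0$ where $\tilde U\ne U$. Since
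$\la\Psi-W$ is usc, the local maximum at $0$ persists when $U$ is replaced by
$\tilde U$. Consider the psh function
$$Q=(1-\la)\tilde U+\la(\Psi-b|z|^2).$$
On a small closed ball $B$, the function $Q-W$ attains its maximum only at $0$.

Let $z_\de$ maximize $Q_\de-W$ on $B$. As $Q_\de\ge Q$,
$$Q_\de(z_\de)-W(z_\de)\ge Q(0)-W(0).$$
Take a sequence $\de\to0$ along which $z_\de$ converges to some $z^*$. The
continuous functions $Q_\de$ decrease to $Q$, so
$\limsup Q_\de(z_\de)\le Q(z^*)$. It follows that $z^*=0$ and
$\limsup W(z_\de)\le W(0)$.

Thus $z_\de$ is eventually an interior point, where $Q_\de$ plus a constant
touches $W$ from below. Since $HQ_\de\ge(1-\la)H\tilde U_\de+\la bI$, we get
$$(1-\la)^nc+(\la b)^n\le\det HQ_\de(z_\de)\le e^{W(z_\de)}f(z_\de).$$
Letting $\de\to0$ and then $\eta\to0$ gives
$(1-\la)^ne^{U(0)}f(0)+(\la b)^n\le e^{W(0)}f(0)$. Hence $f(0)>0$ and the
result follows.
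\end{proof}

\begin{proof}[Proof of Theorem A (i)]
Let $\omega+dd^c\p$ dominate a hermitian metric. Subtracting a constant, we
may assume $\p\le w$. The usc function $(1-\la)u+\la\p-w$ attains its maximum
at some $x_0\in X$. If this maximum is finite, Proposition \ref{prop:local}
applies in a chart at $x_0$. So in any case, everywhere on $X$,
$$(1-\la)u+\la\p-w\le(1-\la)(u-w)(x_0)\le-n\log(1-\la).$$
Letting $\la\to0$ yields $u\le w$ on $\{\p>-\infty\}$.
\end{proof}

\begin{coro}\label{cor:ball}
Let $u$ be a bounded subsolution and $w$ a bounded supersolution on $X$. If
$u\le w$ outside a ball $B$ which is relatively compact in a chart, then
$u\le w$ on $X$.
\end{coro}

\begin{proof}
Repeat the argument on a slightly larger closed ball, with
$\Psi=|z|^2-C\le W$. The maximum is either nonpositive or attained in $B$.
\end{proof}

\subsection{A counterexample to the global statement}\label{sec:example}

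Let $X$ be the blow-up of $\PP^2$ at $0\in\C^2$, with exceptional curve $E$.
Set
$$
\omega=dd^c\log(1+|z|^2),\qquad v=\frac{1+|z|^2}{16|z|^2}\,\omega^2,\qquad
u=\log\frac{(1+|z|)^2}{1+|z|^2}.
$$
Then $\omega$ is smooth and semipositive on $X$, with $\omega|_E=0$. The form
$v$ is smooth and positive, because $\omega^2$ vanishes like $|z|^2$ along $E$.

The function $u$ is continuous on $X$ and $0\le u\le\log2$. Near $E$ and the
line at infinity it is comparable to the distance to these curves, so no
${\mathcal C}^2$ function touches it from above on them. Elsewhere it is
smooth and $\omega$-psh, and
$$
(\omega+dd^cu)^2=\frac{(dd^c|z|^2)^2}{2|z|^2(1+|z|)^3}
\ge\frac{(dd^c|z|^2)^2}{8|z|^2(1+|z|^2)^2}=2v\ge e^uv.
$$
So $u$ is a subsolution. Now define a bounded lsc function by
$$w=\log16\ \text{ on }X\setminus E,\qquad w=-1\ \text{ on }E.$$
Let $q$ touch $w$ from below at $x$, with $\omega+dd^cq\ge0$ at $x$. If
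$x\notin E$, then $dd^cq\le0$ at $x$, so
$(\omega+dd^cq)^2\le\omega^2\le16v=e^qv$ there. If $x\in E$, then $q|_E$ has a
local maximum at $x$. Hence $\omega+dd^cq$ vanishes on $T_xE$, and
$(\omega+dd^cq)^2=0$ at $x$.

Thus $w$ is a supersolution, and $u=0>w$ on $E$. This contradicts
\cite[Theorem A]{EGZ11}.

\section{Comparison beyond the ample locus}

From now on $v>0$. For a bounded $\omega$-psh function $\f$, let
$\MA(\f)=(\omega+dd^c\f)^n$ be its Bedford-Taylor measure. We use the
following classical facts about bounded $\omega$-psh functions.

\begin{enumerate}[(P1)]
\item $\MA$ is continuous along uniformly bounded monotone sequences. The
supremum of a family bounded from above equals its usc regularization outside
a locally pluripolar set \cite{BT82}.
\item $\MA(\max(\f,\p))=\MA(\f)$ on $\{\f>\p\}$ \cite{BT87}.
\item $\int_{\{\f<\p\}}\MA(\p)\le\int_{\{\f<\p\}}\MA(\f)$. This holds on a ball
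in which $\{\f<\p\}$ is relatively compact \cite{BT82}. It also holds on $X$,
K\"ahler or not: it follows from (P2) and the equality
$\int_X\MA(\f)=\int_X\omega^n$ given by Stokes' theorem.
\item On a ball, $\MA(\f)=e^\f v$ has a bounded solution with any prescribed
continuous boundary values \cite{Ceg}.
\end{enumerate}

An inequality between $\omega$-psh functions holds everywhere once it holds
almost everywhere. So (P3) gives
\begin{equation}\label{eq:cp}
\MA(\f)\le e^\f v\ \text{ and }\ \MA(\p)\ge e^\p v\quad\Longrightarrow\quad\p\le\f.
\end{equation}
This is valid on $X$, and on a ball if $\liminf(\f-\p)\ge0$ at the boundary.

\subsection{Viscosity and pluripotential inequalities}

The following dictionary is essentially in \cite{EGZ11}. Lemma
\ref{lem:trunc} shortens its proof.

\begin{lem}\label{lem:dict}
A bounded usc function $\f$ is a subsolution if and only if it is
$\omega$-psh and $\MA(\f)\ge e^\f v$. If $\f$ is bounded, $\omega$-psh and
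$\MA(\f)\le e^\f v$, then its lsc regularization $\f_*$ is a supersolution.
\end{lem}

\begin{proof}
We work with \eqref{eq:loc} and set $dV=(dd^c|z|^2)^n$. A bounded subsolution
$U$ is psh by Lemma \ref{lem:conv} with $c=0$. Fix $\eta>0$. Around any point,
taken as origin, choose a ball $B$ on which $f\le e^\eta\inf_Bf$ and
$(e^{\sup U}\inf_Bf)^{1/n}|z|^2<\eta$. For $s\le\sup U$ and $c=e^s\inf_Bf$,
Lemma \ref{lem:trunc} and (P1) give $(dd^c\tilde U)^n\ge c\,dV$. By (P2),
$$(dd^cU)^n\ge c\,dV\ge e^{U-3\eta}f\,dV\quad\text{on }B\cap\{s+\eta<U\le s+2\eta\}.$$
Finitely many such sets cover $B$. As the point and $\eta$ are arbitrary,
$(dd^cU)^n\ge e^Uf\,dV$.

Conversely, let $U$ be psh and satisfy this inequality, and let $q$ touch $U$
from above at $0$. The submean inequality on lines gives $Hq(0)\ge0$. Suppose
that $\det Hq<e^qf$ at $0$. Choose $\e>0$, then a ball, then $\eta>0$, all
small. On this ball $q'=q+\e|z|^2-\eta$ is psh, $\det Hq'<e^{q'}f$, and
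$q'\ge U$ near the boundary. By \eqref{eq:cp}, $q'\ge U$, which is false
at $0$.

Finally, let $(dd^cU)^n\le e^Uf\,dV$. Suppose that $q$ touches $U_*$ from
below at $0$, with $Hq\ge0$ and $\det Hq>e^qf$ at $0$. The same argument shows
that $q-\e|z|^2+\eta\le U$ on a small ball, which contradicts $q(0)=U_*(0)$.
\end{proof}

\subsection{Proof of Theorem A (ii)}

We use the classical balayage method. For a related study of envelopes of
supersolutions on K\"ahler manifolds, see \cite{GLZ}.

Let $\mathcal F$ be the family of bounded subsolutions lying below $w$. It is
stable under maxima and contains $u-C$ for large $C$. Set
$\f=(\sup\mathcal F)^*$.

Fix a small ball $B$ and $\p\in\mathcal F$. Apply (P4) to continuous boundary
data decreasing to $\p|_{\partial B}$. By \eqref{eq:cp} and (P1), the
solutions decrease to a solution $\hat\p\ge\p$ in $B$, and
$\limsup_{z\to\zeta}\hat\p(z)\le\p(\zeta)$ for $\zeta\in\partial B$. Extend
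$\hat\p$ by $\p$ outside $B$. The result is usc. It is a subsolution in $B$ by
Lemma \ref{lem:dict}. At the other points, a function touching $\hat\p$ from
above also touches $\p$. So $\hat\p$ is a subsolution on $X$, and
$\hat\p\in\mathcal F$ by Corollary \ref{cor:ball}.

Choquet's lemma gives $\p_j\in\mathcal F$ with $(\sup\p_j)^*=\f$. Replace
$\p_j$ inductively by the balayage of $\max(\p_j,\p_{j-1})$. The new sequence
is increasing and solves the equation in $B$. By (P1), $\MA(\f)=e^\f v$ in
$B$, hence on $X$.

Lemma \ref{lem:dict} and \eqref{eq:cp} now give $u\le\f$. By construction
$\f\le w^*$ everywhere, and $\f\le w$ outside a locally pluripolar set. \qed

\subsection{Proof of Theorem A (iii) and Corollary B}

Choose $C\ge\sup u$ with $\omega^n\le e^Cv$. Define a bounded lsc function by
$$w=C\ \text{ on }X\setminus Z,\qquad w=(u|_Z)_*-1\ \text{ on }Z.$$
It is a supersolution outside $Z$, as in Section \ref{sec:example}. Let $q$
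touch $w$ from below at $x\in Z$. It suffices to show that $\omega+dd^cq$ is
not positive definite at $x$.

Suppose it is. For small $\e$, a small ball $B$ centered at $x$ and small
$\eta>0$, the function $q'=q+1-\e|z|^2+\eta$ is strictly $\omega$-psh on $B$.
The set $\{u<q'\}\cap Z$ is nonempty, open in $Z$ and relatively compact in
$B$. The function equal to $\max(u,q')$ on $Z\cap B$ and to $u$ on
$Z\setminus B$ therefore lifts to a bounded $\omega$-psh function on a
desingularization of $Z$. It equals $q'$ on a nonempty open set, so its
Monge-Amp\`ere mass is positive. But this mass is $\int_Z\omega^k=0$. This
proves (iii).

In Corollary B, the class $\{\omega\}$ contains a positive current with
bounded potentials, so it is nef \cite{Dem}. Lemma \ref{lem:dict} gives
$\int_X\omega^n>0$, so it is big \cite{DP}. For a nef and big class, the
complement of the ample locus is the union of the sets $Z$ in (iii)
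\cite[Theorem 1.1]{CT}. It is empty exactly when the class is K\"ahler
\cite[Theorem 3.17]{Bou}. Now apply (i) and (iii). \qed

\section{A discontinuous solution to $(\omega+dd^c\f)^n=e^\f v$}

Write $x=(t,a)$ for a point of $\C^2$, and set
$$
Z_1=\C^2,\quad g_1(t,a)=(t,a/2),\qquad Z_2=\{a=t^2\},\quad g_2(t,a)=(t/2,t/2).
$$
The points $x_k=(2^{-k},2^{-k})$ satisfy $g_1^kx_k\in Z_2$ and
$g_2g_1^kx_k=x_{k+1}$. Hence a \emph{continuous} function $G$ such that
\begin{equation}\label{eq:mono}
G(g_ix)\le G(x)\qquad(x\in Z_i,\ i=1,2)
\end{equation}
satisfies $G(0)\le G(x_k)$ for all $k$. We first show that a bounded psh
function need not. We then build a manifold whose geometry imposes
\eqref{eq:mono}.

\subsection{A plurisubharmonic function of two variables}

For $\phi$ psh, put $\phi(x;r)=\max_{|x'-x|\le r}\phi(x')$. The function
$\phi(x;|\zeta|)$ is psh in $(x,\zeta)$, being the usc supremum of the
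functions $\phi(x+\zeta b)$, $|b|\le1$.

\begin{lem}\label{lem:phi}
There is a psh function $\phi$ near $0\in\C^2$ with $\frac12\le\phi\le2$,
$\phi(0)=1$ and $\phi(x_k)=\frac12+2^{-k}$ for large $k$, such that
\begin{equation}\label{eq:robust}
\phi(g_ix;r^{22})\le\phi(x;r)
\end{equation}
for $i=1,2$, all small $x\in Z_i$ and all small $r\ge0$.
\end{lem}

\begin{proof}
The discs $D_k=\{|2^ks-1|<1/4\}$, $k\in\Z$, have disjoint closures. Take a
smooth function $0\le\vartheta\le1$, compactly supported in $\{|s|<1/4\}$ and
equal to $1$ near $0$. On $\C^*$, set
$$\ell(s)=\sum_{k\in\Z}\vartheta(2^ks-1)\log|2^ks-1|.$$
Then $\ell\le0$ and $\ell(2s)=\ell(s)$. The Levi form of $\ell$ is at least
$-C|ds/s|^2$. For $(t,a)$ small, let $\phi=|t|+1$ if $t\notin\bigcup D_k$, and
$$
\phi=|t|+\max\Big\{\tfrac12,\ \ 1+10^{-k}\ell(t),\ \
|a|^{3^{-k}}+10^{-k-1}\ell(a/t)\Big\}\quad\text{if }t\in D_k.
$$
The third entry can be omitted where $|a|^{3^{-k}}<1/2$, and we omit it at
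$a=0$. Only large $k$ occur. The bounds and the stated values of $\phi$ are
clear.

For $t\in D_k$, the Levi form of $|t|$ is at least $c\,2^{-k}|dt/t|^2$. That of
$|a|^{3^{-k}}$ is at least $c\,9^{-k}|da/a|^2$ where $|a|^{3^{-k}}>1/4$. These
absorb the negative contributions of $\ell$, which have order $10^{-k}$. So
$\phi$ is psh for $t\in D_k$. Near $\partial D_k$ the maximum equals $1$, so
$\phi$ is psh on $\{t\ne0\}$. It is bounded, and its upper limit at each point
of $\{t=0\}$ is $1$. Hence it is psh.

We have $\phi\circ g_1\le\phi$ and $B(g_1x,r/2)\subset g_1B(x,r)$. This gives
\eqref{eq:robust} for $i=1$. Now let $x=(t,t^2)$, and let $(t',a')$ be within
$r^{22}$ of $(t/2,t/2)$. If $r\ge3|t|$, then
$$\phi(t',a')\le1+r/6+r^{22}\le1+2r/3=\phi(-2r/3,t^2)\le\phi(x;r).$$

Assume $r<3|t|$ and put $s=2t'$. Then $|s-t|\le2r^{22}$ and
$|a'/t'-1|\le r^{20}$. It suffices to find $s^*$ with $|s^*-s|\le2r^2$ and
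$\phi(t',a')\le\phi(s^*,s^{*2})$, since $(s^*,s^{*2})$ is then within $r$
of $x$. If $s\notin\bigcup D_k$, take $s^*=s$. If $s\in D_k$, then
$t'\in D_{k+1}$ and $\ell(a'/t')\le10\log r^2$, so
$$
\phi(t',a')\le\frac{|s|}2+
\max\Big\{\tfrac12,\ 1+10^{-k-1}\max\big(\ell(s),\log r^2\big)\Big\}.
$$
If $\ell(s)\ge\log r^2$, take $s^*=s$. Otherwise $|2^ks-1|<r^2$, and we take
$s^*=2^{-k}(1+r^2)$. In both cases $s^*\in D_k$, $|s^*|\ge|s|$ and
$\ell(s^*)=\max(\ell(s),\log r^2)$. Moreover
$1-|s^{*2}|^{3^{-k}}=O(k3^{-k})\le|s^*|/2$. The first and third entries in the
definition of $\phi$ therefore give
\[
\phi(s^*,s^{*2})\ge\frac{|s^*|}2+
\max\Big\{\tfrac12,\ 1+10^{-k-1}\ell(s^*)\Big\}\ge\phi(t',a').\qedhere
\]
\end{proof}

\subsection{From a singular variety to a manifold}

We shall impose \eqref{eq:mono} on a reducible variety $Y$. This subsection
explains how to pass from $Y$ to a manifold.

Let $Y$ be a proper closed reduced subvariety of a connected projective
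manifold $M$, and let $\theta$ be a smooth closed real $(1,1)$-form on $M$.
Fix a very ample hermitian line bundle $A$ with curvature $\omega_A>0$, and
sections $f_1,\dots,f_l$ of $A$ generating the ideal of $Y$. Put
$|f|^2=\sum|f_i|^2$.

\begin{defi}
A function is \emph{negligible} if it is locally of the form
$\mathrm{Re}\sum b_if_i$ with smooth coefficients $b_i$.

A \emph{profile} on an open set $O\subset M$ is a bounded function
$\Phi(m,r)$, defined for $m\in O$ and small $r\ge0$, such that
$\Phi(m,|\zeta|)$ is $\theta$-psh in $(m,\zeta)$.

Two functions $\Phi(m,r),\Phi'(m,r)$, nondecreasing in $r$, are
\emph{equivalent} at $m_0\in Y$ if there is $C>1$ such that
$$\Phi(m,r)\le\Phi'(m,Cr)+Cr\quad\text{and}\quad\Phi'(m,r)\le\Phi(m,Cr)+Cr$$
for $m$ near $m_0$ and $|f(m)|\le r\le1/C$.
\end{defi}

This is an equivalence relation. We also recall a standard fact. If
$\Phi(m,|\zeta|)$ is psh, then $\Phi$ is nondecreasing in $r$, and
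$\Phi(F,\varrho)$ is psh whenever $F$ is holomorphic and $\varrho\ge0$ is
continuous with $\log\varrho$ psh. For smooth data this is the chain rule, and
the general case follows by decreasing approximation.

\begin{prop}\label{prop:ext}
Assume that $Y$ is covered by open sets $O_\alpha\subset M$ carrying
\begin{itemize}
\item negligible functions $e_\alpha$ with $\theta+dd^ce_\alpha\ge0$;
\item profiles $\Phi_\alpha$, such that $\Phi_\alpha$ and $\Phi_\beta$ are
equivalent at each point of $Y\cap O_\alpha\cap O_\beta$.
\end{itemize}
Then there are a projective manifold $X$, a smooth closed form $\omega\ge0$ of
positive volume, a morphism $\mu:X\to M$ and a set $\tilde Y\subset X$ with
$\mu(\tilde Y)=Y$, such that:
\begin{enumerate}[(a)]
\item some bounded $\omega$-psh function $u$ equals $\Phi_\alpha(\mu,0)$ on
$\tilde Y\cap\mu^{-1}(O_\alpha)$ for all $\alpha$;
\item every continuous $\omega$-psh function $\p$ has the form $\p_Y\circ\mu$
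on $\tilde Y$, where $\p_Y$ is continuous, and $\theta$-subharmonic along
holomorphic discs in $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Shrink the cover to a finite one and add $r$ to each profile. By compactness
there are $C>1$ and $r_0>0$ with
\begin{equation}\label{eq:glue}
\Phi_\alpha(m,r)\le\Phi_\beta(m,Cr)\qquad
(m\in O_\alpha\cap O_\beta,\ |f(m)|\le r\le r_0).
\end{equation}
Choose smooth functions $0\le\chi_\alpha\le\log C$, compactly supported in
$O_\alpha$, with $\max_\alpha\chi_\alpha=\log C$ near $Y$. Then choose an
integer $q\ge1$ with $q\omega_A+2dd^c\chi_\alpha\ge0$ for all $\alpha$.

\smallskip
\emph{The manifold.} Take sections $h_1,\dots,h_N$ of $A^{2q+1}$, at least
three of which are nonzero at each point. Let $V$ be the total space of
$(A^{-q})^{\oplus lN}$, with fiber coordinates $z=(z_{ij})$ and norm function
$\tau$. The functions $\log\tau+\chi_\alpha$ are psh on $V$. Set
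$$\QQ=\Big\{(m,z)\in V:\ f_i(m)=\sum_jh_j(m)z_{ij}^2,\quad1\le i\le l\Big\}.$$
This variety meets the zero section exactly in $Y$, and $|f|=O(\tau^2)$ on it.

Each fiber of $\QQ\to M$ is a product of $l$ affine quadrics of rank at least
three. It is irreducible of dimension $l(N-1)$, and the Jacobian of the
equations with respect to $z$ has rank $l$ outside a subset of codimension at
least two. So $\QQ$ is an irreducible local complete intersection, regular in
codimension one. By Serre's criterion it is normal.

Let $\pi:X\to\overline\QQ$ be a projective resolution of the closure of $\QQ$
in the bundle of lines $\PP(\OO\oplus V)$. Let $\mu$ be the projection to $M$,
and let $\tilde Y$ be the inverse image of the zero section.

\smallskip
\emph{The form.} The form $\Theta=dd^c\log(1+\tau^2)$ extends smoothly to
$\PP(\OO\oplus V)$. It is the sum of the fiberwise Fubini-Study form and of
$q\tau^2(1+\tau^2)^{-1}\omega_A$. So it is positive off the zero section.
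Locally along the zero section it dominates a positive multiple of
$|z|^2\omega_A+dd^c|z|^2$.

On $\QQ$, the function $e_\alpha$ is locally the restriction of
$\mathrm{Re}\sum b_ih_jz_{ij}^2$, whose Levi form is
$O(|z|^2\omega_A+dd^c|z|^2)$. Hence $\pi^*\theta\ge-C'\pi^*\Theta$ near
$\tilde Y$. For all large $K$ the form
$$\omega=\pi^*(\theta+K\Theta)$$
is therefore semipositive on $X$, and positive at a general point.

\smallskip
\emph{Proof of (a).} We glue in the manner of Richberg and Demailly
\cite{Ric,Dem}. Choose $0<\tau_0<r_0$ so small that $|f|\le\tau$ and
$\max\chi_\alpha=\log C$ on $\QQ\cap\{\tau<\tau_0\}$. On this set put
$$u_0(m,z)=\max_{\alpha:\ m\in O_\alpha}\Phi_\alpha\big(m,\tau e^{\chi_\alpha(m)}\big).$$
Each term is $\theta$-psh. By \eqref{eq:glue}, a term with $\chi_\alpha(m)=0$
is dominated by one with $\chi_\beta(m)=\log C$. So near a point $(m_0,z_0)$
only the indices with $m_0\in\operatorname{supp}\chi_\alpha$ matter, and $u_0$
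is $\theta$-psh. It is also bounded. For large $K$, the function
$$u=\max\big\{u_0-K\log(1+\tau^2),\ \inf u_0\big\}$$
is constant where $\tau\ge\tau_0/2$. Extend it by this constant and pull it
back to $X$. It has the required properties.

\smallskip
\emph{Proof of (b).} The fibers of $\pi$ over the normal variety $\QQ$ are
compact and connected, and $\p$ is psh on them. So $\p$ descends to a
continuous function on $\QQ$. Let $\p_Y$ be its restriction to $Y$. Since
$\pi$ is proper and onto, a germ of disc in $Y$ lifts to $X$ after a ramified
covering. As $\Theta$ restricts to zero on the zero section, $\p_Y$ is
$\theta$-subharmonic along the disc.
\end{proof}

\subsection{Failure of continuous approximation}

\begin{prop}\label{prop:gap}
There are a projective manifold $X$, a smooth closed form $\omega\ge0$ of
positive volume, a bounded $\omega$-psh function $u$, points $p,p'\in X$ and
$\gamma>0$, such that every continuous $\omega$-psh function $\p$ satisfies
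$$\p(p)-\p(p')\le u(p)-u(p')-\gamma.$$
\end{prop}

\begin{proof}
\emph{Step 1: the variety $Y$.} Let $F$ be a unitary flat line bundle on an
elliptic curve, with monodromy dense in the circle. Let $\xi$ be the fiber
coordinate in a local flat unit frame. Compactify $F$ to a ruled surface $S$
by adding a section at infinity. Mark the points $\xi=0$ and $\xi=1$ in one
fiber. (Compare \cite[Section 4.1]{Qin}. The use of such bundles goes back to
Grauert.)

Take two copies $S_1,S_2$ of $S$, with marked points $0_i,1_i\in S_i$, and
three copies $P_0,P_1,P_2$ of $\PP^1$. For $i=1,2$, glue $0\in P_i$ to a point
of $P_0$, glue $\infty\in P_i$ to $1_i$, and glue $0_i$ to a point of $P_0$.
Use four distinct points of $P_0$, and let $o$ be a fifth. The resulting
variety $\Gamma$ consists of $P_0$ with two loops attached. It is projective,
since an ample bundle descends under the identification of finitely many
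points and stays ample.

Set $g_1'(t,a)=(0,\sqrt3\,a/2)$ and $g_2'(t,a)=(t/\sqrt2,a)$. Then
$|g_ix|^2+|g_i'x|^2=|x|^2$, so there is $T_i\in U(4)$ with
$T_i(x,0)=(g_ix,g_i'x)$. Define a unitary flat bundle $\mathcal W$ on $\Gamma$
as follows. It is $\C^2\oplus\C^2$ on $P_0\cup P_1\cup P_2$, and the pull-back
of $\C^2\oplus F^{\oplus2}$ on $S_i$. These are glued by the identity at $0_i$
and by $T_i$ at $1_i$. Write $y=(y',y'')$ for the fiber coordinates.

Let $Y^\circ\subset\mathcal W$ be the union of the following five pieces:
$$
\begin{array}{lll}
\C^2\times P_0: & y=(x,0), & x\in\C^2,\\
Z_i\times P_i: & y=(x,0), & x\in Z_i,\\
Z_i\times F\ \text{ (over $F\subset S_i$)}: & y=(g_ix,\ \xi g_i'x), & x\in Z_i.
\end{array}
$$
The restriction of $g_i$ to $Z_i$ has a polynomial left inverse, namely
$(t,2a)$ for $i=1$ and $(2t,4t^2)$ for $i=2$. So the last parametrization is a
closed embedding over $F$. The gluing identifies $(x,1_i)\in Z_i\times F$ with
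$(x,\infty)\in Z_i\times P_i$, and $(x,0_i)$ with a point of
$\{g_ix\}\times P_0$.

The parameter $x$ is a holomorphic map on $Y^\circ$ away from the fibers over
$0_1,0_2$. Indeed, near $1_i$ we have $y'=g_ix$ on both branches, in the flat
frame coming from $S_i$.

Let $Y$ be the closure of $Y^\circ$ in $\PP(\OO\oplus\mathcal W)$, with its
reduced structure.

\smallskip
\emph{Step 2: the form $\theta$.} Let $L$ be the line bundle on $Y$ of the
divisor at infinity, that is, $\OO(1)$ twisted by the sections at infinity of
$S_1$ and $S_2$. Let $\sigma$ be its canonical section. Take a smooth convex
function $\Lambda$ with $\Lambda(s)=0$ for $s\le1$ and $\Lambda(s)=s-2$ for
$s\ge3$. On $Y^\circ$ put
$$\rho=\log(1+|y|^2)+\Lambda(\log|\xi|^2)\ge0,$$
the second term being $0$ over the curves $P_j$. Put $\rho=+\infty$ on
$Y\setminus Y^\circ$. The formula $|\sigma|^2=e^{-\rho}$ defines a metric on
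$L$. Its local weights are
\begin{equation}\label{eq:weight}
\log\sum_{j=0}^4|s_j|^2+\Lambda(\log|\xi|^2),
\end{equation}
where the holomorphic functions $s_j$ are homogeneous fiber coordinates in a
flat unitary frame. The second term is to be replaced by $0$ near the $P_j$,
and by $-2$ near $\xi=\infty$.

Write $L$ as a quotient of two very ample bundles. This embeds $Y$ in a
product $M$ of two projective spaces, to which $L$ extends. Near each point of
$Y$, extend the holomorphic functions in \eqref{eq:weight} to a small open set
$O_\alpha\subset M$. This gives a smooth semipositive metric on
$L|_{O_\alpha}$.

Holomorphic identities on $Y$ hold in $M$ modulo the $f_i$. By Taylor's
formula, the weights of two such metrics therefore differ by a negligible
function. Patch them by a partition of unity into a smooth metric on $L\to M$,
and let $\theta$ be its curvature. We obtain negligible functions $e_\alpha$
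with $\theta+dd^ce_\alpha\ge0$. Near points of $Y^\circ$ we have
$\theta+dd^ce_\alpha=dd^c\rho_\alpha$, where the $\rho_\alpha$ are smooth
extensions of $\rho$ with $\rho_\alpha-\rho_\beta=O(|f|)$.

\smallskip
\emph{Step 3: the profiles.} Fix a small $c>0$. On $\{\rho<3c\}$ the vectors
$x$ and $y$ are small, and $\log|\xi|<3/2$. Near $1_i$, extend $\xi$ by $1$
over $P_i$. Near $0_i$, let $\kappa$ be a coordinate on $P_0$ vanishing at
$0_i$, extended by $0$ over $S_i$. Both are holomorphic on $\Gamma$.

Put $\nu=1/22$. Given a point of $\{\rho<3c\}$, extend the functions
$x,y',\xi,\kappa$ that occur below holomorphically to a neighborhood in $M$.
According to the image of the point in $\Gamma$, define
$$
\Psi(m,r)=\left\{
\begin{array}{lll}
\phi(x;r^\nu) & \text{over }\Gamma\setminus(S_1\cup S_2), & \text{(I)}\\[2pt]
\max\big\{\phi(g_ix;r),\ \phi(x;r^\nu)+\log|\xi|\big\}
 & \text{over }S_i\setminus\{0_i\}, & \text{(II)}\\[2pt]
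\phi\big(y';\ r^\nu(r+|\kappa|)^{1-\nu}\big) & \text{over }0_i. & \text{(III)}
\end{array}\right.
$$
With $r=|\zeta|$, each radius has psh logarithm, so $\Psi(m,|\zeta|)$ is psh.
Also $\frac12\le\Psi\le4$.

The equivalence class of $\Psi$ does not depend on the extensions. Indeed, let
$|f|\le r$. Each radius $\varrho$ satisfies $\varrho(r)\ge r$ and
$\varrho(Cr)\ge C^\nu\varrho(r)$. A change of extensions moves the center of
the ball by $O(r)$ and multiplies its radius by a bounded factor. Both effects
are absorbed on replacing $r$ by $Cr$. The term $\log|\xi|$ matters only where
$|\xi|>e^{-2}$, and there it changes by $O(r)$.

Next, the formula chosen at a point is equivalent, at all nearby points of
$Y$, to the formula chosen there. The type of formula can change in three
ways.
\begin{itemize}
\item \emph{Over $P_0$, near $0_i$.} Here $\kappa\ne0$ and $y'=x$. The radius
in (III) is locally comparable to $r^\nu$, so (III) is equivalent to (I).
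\item \emph{Over $S_i$, near $0_i$.} Here $\kappa=O(|f|)$ and $y'=g_ix$ on
$Y$. The radius in (III) is comparable to $r$. Since $\xi$ is small, (II)
reduces to its first term. So (III) is equivalent to (II).
\item \emph{Over $P_i$, near $1_i$.} Here $\xi=1+O(|f|)$, and $x$ is within
$O(|f|)$ of a point $x^*\in Z_i$. By \eqref{eq:robust},
$$\phi(g_ix;r)\le\phi(g_ix^*;Cr)\le\phi(x^*;(Cr)^\nu)\le\phi(x;(C'r)^\nu).$$
So (II) is equivalent to (I).
\end{itemize}

Take each $O_\alpha$ to be a small neighborhood of a point of $Y$, and set
$$
\Phi_\alpha=e_\alpha+\max\Big\{\frac c4\Psi-\rho_\alpha,\ -c\Big\}
\qquad\text{or}\qquad\Phi_\alpha=e_\alpha-c,
$$
according as $\rho<3c$ or $\rho\ge3c$ at this point. In the second case we
require $\rho>2c$ on $O_\alpha\cap Y$. These functions are profiles. The first
formula reduces to the second where $\rho_\alpha>2c$, so they are pairwise
equivalent along $Y$. Proposition \ref{prop:ext} now provides $X$, $\omega$
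and $u$.

\smallskip
\emph{Step 4: the inequality.} Let $\p$ be continuous and $\omega$-psh. The
function $G=\p_Y+\rho$ is continuous on $Y^\circ$ and psh on each of the five
pieces. It is constant on each compact curve $\{x\}\times P_j$. Denote by
$G(x)$ its value on $\{x\}\times P_0$.

Fix $x\in Z_i$ and consider the surface $\{x\}\times F$. The flat leaf through
$1_i$ is a holomorphic image of $\C$, dense in the compact set $\{|\xi|=1\}$.
By Liouville's theorem and continuity, $G$ is constant on this set. The
constant is $G(x)$, because $\{x\}\times P_i$ joins $(x,1_i)$ to
$\{x\}\times P_0$. The value of $G$ at $(x,0_i)$ is $G(g_ix)$. The maximum
principle in the marked fiber therefore gives \eqref{eq:mono}. Hence
$G(0)\le G(x_k)$.

Fix a large $k$, and choose $p,p'\in\tilde Y$ over the points $(0,o)$ and
$(x_k,o)$ of $\C^2\times P_0$. We have shown that
$\p(p)-\p(p')\le\rho(x_k,o)$. On the other hand $u=\frac c4\phi-\rho$ at these
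two points, so
$$u(p)-u(p')=\rho(x_k,o)+\frac c4\Big(\frac12-2^{-k}\Big).$$
The last term is the required $\gamma$.
\end{proof}

\subsection{Proof of Theorem C}

The link between continuous approximation and continuity of solutions is
known \cite[Theorem 3.8]{GLZ}. We give the short argument, which uses Berman's
approximation of envelopes \cite{Ber}.

Keep the notation of Proposition \ref{prop:gap}. Choose a smooth volume form
$dV>0$ and a smooth function $h\ge u$ with $h(p')\le u(p')+\gamma/2$. For a
semipositive form of positive volume on a compact K\"ahler manifold, $(DMA)$
has a bounded pluripotential solution \cite[Theorem 4.1]{EGZ09},
\cite{BEGZ}. Apply this to $j\omega$ and $v_j=j^ne^{-jh}dV$, and write the
solution as $j\f_j$. Then
$$(\omega+dd^c\f_j)^n=e^{j(\f_j-h)}dV.$$
By Lemma \ref{lem:dict}, we may test this equation with $h$ plus a constant at
a maximum point of $\f_j-h$. This gives $\f_j\le h+C/j$.

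In the other direction, set
$u_j=(1-\frac1j)u+\frac1j\f_1-\frac{n\log j}{j}$. Since $u\le h$,
$$(\omega+dd^cu_j)^n\ge j^{-n}e^{\f_1-h}dV\ge e^{j(u_j-h)}dV.$$
So $\f_j\ge u_j$ by \eqref{eq:cp}. Consequently
$$\liminf_{j\to\infty}\big(\f_j(p)-\f_j(p')\big)\ge u(p)-u(p')-\gamma/2.$$
By Proposition \ref{prop:gap}, $\f_j$ is discontinuous for all large $j$. The
data $(X,j\omega,v_j)$ then prove Theorem C. \qed

\section{Concluding remarks}

\subsection{Consequences for the statements of \cite{EGZ11}}

Let $\f$ be the solution in Theorem C. By Lemma \ref{lem:dict}, $\f$ is a
subsolution and $\f_*$ is a supersolution, yet $\f\not\le\f_*$. So global
comparison fails for any notion of supersolution that includes the lsc
regularization of the solution itself.

The same equation has no continuous viscosity solution on $X$. Such a solution
would lie above $\f$ by Theorem A (ii), and below $\f$ by Lemma
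\ref{lem:dict} and \eqref{eq:cp}. Moreover $\MA(\f)=e^\f v$ has bounded
density. Hence Corollary B and Theorem C of \cite{EGZ11} are also false in
their original form. The corrected statements of \cite{EGZ17} are not
affected.

\subsection{The dimension}

The manifold of Theorem C has large dimension, and we have not tried to reduce
it. There is no such example in dimension two \cite{Qin,DZZ}. We do not know
the smallest dimension in which one exists.

\end{document}
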